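\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\sc Theorem\rm}[section]
\newtheorem{lemma}[theorem]{\sc Lemma\rm}
\newtheorem{proposition}[theorem]{\sc Proposition\rm}
\newtheorem{remark}{\sc Remark\rm}[section]
\def\RR{{\mathbb R}}
\def\tr{{\rm tr}}
\def\cF{{\mathcal F}}
\def\cE{{\mathcal E}}
\def\cQ{{\mathcal Q}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\numberwithin{equation}{section}
\begin{document}
\title{Sharp thresholds for the stability and the minimality of the melting hedgehog in the Landau--de Gennes model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the melting hedgehog, the radially symmetric point defect of the Landau--de Gennes theory, on balls of radius $R\le+\infty$. For every $R$ we prove that it loses stability at exactly one temperature, and that the stability boundary is a strictly monotone analytic curve. At each temperature below the supercooling temperature, a single radius (possibly infinite) separates the balls where the hedgehog is the unique global minimizer from those where it is not minimizing. Ring and split-core solutions bifurcate from every point of the stability boundary. Apart from a discrete set of temperatures, minimality is lost strictly before this boundary is reached, through a first-order transition.
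\end{abstract}

\section{Introduction}

Let $\cS_0$ be the space of symmetric traceless $3\times3$ matrices. On a ball $B_R\subset\RR^3$, $0<R\le+\infty$, we study the energy
\begin{equation}\label{energy}
\cF[Q]=\int_{B_R}\Big[\frac12|\nabla Q|^2-\frac{a^2}2|Q|^2-\frac{b^2}3\tr(Q^3)+\frac{c^2}4|Q|^4\Big]\,dx
\end{equation}
of maps $Q:B_R\to\cS_0$ subject to
\begin{equation}\label{BC}
Q=s_+\Big(n\otimes n-\frac13Id\Big)\ \text{ on }\partial B_R,\qquad n=\frac x{|x|},\quad s_+=\frac{b^2+\sqrt{b^4+24a^2c^2}}{4c^2}.
\end{equation}
For $R=+\infty$ this condition is understood as a limit. The constants $b^2,c^2>0$ are fixed, while $a^2>0$ increases as the temperature falls. Ignat, Nguyen, Slastikov and Zarnescu \cite{ODE} proved that there is exactly one radially symmetric critical point. It is the \emph{melting hedgehog} $H=u(|x|)(n\otimes n-\frac13Id)$, where
\[
u''+\frac2ru'-\frac6{r^2}u=-a^2u-\frac{b^2}3u^2+\frac{2c^2}3u^3,\qquad u(0)=0,\quad u(R)=s_+ .
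\]

The question that motivated \cite{ODE} is whether $H$ is stable, or minimizing, under perturbations with no symmetry. Let $\cQ(V)=\frac{d^2}{dt^2}\big|_{t=0}\cF[H+tV]$, computed on the support of $V$. We call $H$ \emph{stable} if $\cQ\ge0$ on $C_c^\infty(B_R;\cS_0)$, and \emph{unstable} otherwise. For finite $R$ we call it \emph{strictly stable} if $\cQ$ is coercive on $H^1_0$. It is then a strict local minimizer in $H^1$. By \cite[Theorem 1.2]{Stab}, there are $a_0^2,a_1^2>0$ such that
\begin{equation}\label{known}
\text{on $\RR^3$, $H$ is stable if $a^2<a_0^2$ and unstable if $a^2>a_1^2$.}
\end{equation}

Our purpose is to close the gap between these two regimes, on the whole space and on all balls, and to treat global minimality as well. The obstacle is that $u$ is not explicit and changes with the parameters, so the coefficients of $\cQ$ are not monotone in $a^2$ or in $R$. A priori, stability and minimality could be lost and regained many times.

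Let $\Pi_0,\Pi_1,\Pi_2$ be the orthogonal projections of $\cS_0$ onto $\RR(n\otimes n-\frac13Id)$, $\{n\otimes X+X\otimes n:X\perp n\}$ and $\{S:Sn=0\}$. Our first result describes the stability region.

\begin{theorem}\label{thm:stab}
There exist $a_*^2\in(0,+\infty)$ and an analytic, strictly decreasing bijection $R_s:(a_*^2,+\infty)\to(0,+\infty)$ with the following properties. Set $R_s(a^2)=+\infty$ for $a^2\le a_*^2$.

(i) On $\RR^3$, the hedgehog is stable if and only if $a^2\le a_*^2$.

(ii) On a finite ball $B_R$, it is strictly stable if $R<R_s(a^2)$ and unstable if $R>R_s(a^2)$.

(iii) If $R=R_s(a^2)<+\infty$, it is stable, and the kernel of $\cQ$ is the five-dimensional space of maps
\begin{equation}\label{kernel}
V_E=v_0(|x|)\,\Pi_0E+v_1(|x|)\,\Pi_1E+v_2(|x|)\,\Pi_2E,\qquad E\in\cS_0 .
\end{equation}
Here the $v_i$ are fixed functions, positive on $[0,R)$, with $v_i(0)=1$.
\end{theorem}

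In particular, every ball has exactly one critical temperature. The second result shows that global minimizers lose radial symmetry at most once as the ball grows.

\begin{theorem}\label{thm:min}
For every $a^2>0$ there is $R_m(a^2)\in(0,R_s(a^2)]$ with the following properties.

(i) Let $R$ be finite. Among all $Q\in H^1(B_R;\cS_0)$ satisfying \eqref{BC}, the hedgehog is the unique minimizer of $\cF$ if $R<R_m$, is a minimizer if $R=R_m$, and is not a minimizer if $R>R_m$.

(ii) The hedgehog on $\RR^3$ is minimizing under all compactly supported perturbations if and only if $R_m=+\infty$.
\end{theorem}

Both proofs transport perturbations from one hedgehog to a neighbouring one in such a way that the energy becomes monotone. When the radius varies, we use the dilation that fixes $b^2$ and $u''(0)$. This works at the nonlinear level. When the temperature varies, we keep fixed the ratios of the perturbation to $u'/u''(0)$ and $u/(ru''(0))$. The derivative of the critical part of $\cQ$ is then a weighted quadratic form, whose sign follows from a Hardy inequality and from estimates on the derivative of $u$ with respect to the temperature.

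\subsection{Physical relevance and the nature of the transition}

Problem \eqref{energy}--\eqref{BC} models a nematic droplet with radial anchoring. Penzenstadler and Trebin \cite{PT} predicted that the core of the hedgehog can open into a small disclination ring. The axially symmetric computations of Mkaddem and Gartland \cite{MG} show a first-order transition to this ring. They also show a \emph{split core}, a disclination segment with isotropic ends, which branches off where the hedgehog becomes unstable. The next theorem establishes much of this picture. We call \emph{defect set} of $Q$ the set where its largest eigenvalue is not simple.

\begin{theorem}\label{thm:bif}
(i) For every $a^2>a_*^2$, a curve $(R(t),Q_t)$ of axially symmetric critical points of \eqref{energy}--\eqref{BC} bifurcates from the hedgehog at $R(0)=R_s(a^2)$. For small $t>0$, $Q_t$ has no zero and its defect set is one circle. For small $t<0$, the defect set is a segment of the axis, whose two endpoints are the only zeros of $Q_t$.

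(ii) There is a set $\Sigma\subset(a_*^2,+\infty)$, with finitely many points in $[A,+\infty)$ for each $A>a_*^2$, such that the following holds if $a^2\in(a_*^2,+\infty)\setminus\Sigma$. The bifurcation is transcritical, i.e.\ $R'(0)\neq0$, and $R_m<R_s$. At $R=R_m$ the hedgehog coexists with a non-radial minimizer. For $R_m<R<R_s$ it is a strict local minimizer but not a global one.
\end{theorem}

\begin{remark}
We do not prove that $R_m=+\infty$ for small $a^2$, that $R_m$ is monotone in $a^2$, or that $\Sigma$ is empty. The constant $a_*^2c^2/b^4$ is universal, but we do not compute it.
\end{remark}

\subsection{Related literature and organization of the paper}

Rosso and Virga \cite{RV} studied the stability of $H$ under restricted perturbations. Instability at low temperature is due to Gartland and Mkaddem \cite{GM}; see also \cite{Maj}. The closest earlier result is \eqref{known}, which we use only to know that $0<a_*^2<+\infty$. The separation of variables in Section \ref{sec:modes} comes from \cite{Stab}. So does the use of Hardy decompositions built from the profile, which for Ginzburg--Landau vortices goes back to Mironescu \cite{Mir}.

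Global minimality of $H$ was known on small balls, by convexity, and known to fail at low temperature \cite{GM,CL}. Ring and split-core solutions have been constructed under a norm constraint \cite{Yu,DMP} and at very low temperature \cite{TY}. Di Fratta, Slastikov and Zarnescu \cite{DSZ} recently proved that unit-norm minimizers of the Dirichlet energy are axially symmetric.

For the Ginzburg--Landau energy, the vortex is minimizing on every ball, as shown by Chen, Liu, Wei and Yang \cite{CLWY} and by Ignat and Nguyen \cite{IN} through a comparison with the entire vortex. Theorem \ref{thm:min}(ii) is a counterpart of that comparison in a model where symmetry does break. Scaling was used in \cite{DELT} to obtain a single symmetry-breaking curve for the Caffarelli--Kohn--Nirenberg inequalities.

Section \ref{sec:profile} contains the estimates on the profile. Section \ref{sec:mono} establishes the two monotonicity properties and ends with the proof of Theorem \ref{thm:stab}. Theorems \ref{thm:min} and \ref{thm:bif} are proved in Sections \ref{sec:min} and \ref{sec:bif}. The appendices recall the separation of variables and two maximum principles for $Q$-tensors.

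\section{The profile and its dependence on the parameters}\label{sec:profile}

\subsection{Rescaling and first estimates}

Set
\[
m^2=2a^2+\frac{b^2s_+}3,\qquad \theta=\frac{a^2}{m^2},\qquad \beta=1-2\theta,\qquad\gamma=1-\theta,\qquad\rho=mR .
\]
Then $a^2c^2/b^4=\theta\gamma/(6\beta^2)$. Hence $a^2\mapsto\theta$ is an increasing analytic bijection from $(0,+\infty)$ to $(0,\frac12)$. Also, $m$ increases to $+\infty$ with $a^2$. We allow $\theta\in(0,\frac12]$ from now on; the endpoint corresponds to $b^2=0$.

We multiply lengths by $m$ and divide $Q$ by $\sqrt{2/3}\,s_+$. Up to a positive factor, the energy becomes
\[
\cF[Q]=\int_{B_\rho}\Big[\frac12|\nabla Q|^2-\frac\theta2|Q|^2-\frac{\beta\sqrt6}3\tr(Q^3)+\frac\gamma4|Q|^4\Big]dx .
\]
The hedgehog becomes $H=h(r)N(n)$, where $N(n)=\sqrt{3/2}\,(n\otimes n-\frac13Id)$ and
\begin{gather}
h''+\frac2rh'-\frac6{r^2}h=hf(h),\qquad h(0)=0,\quad h(\rho)=1,\label{ODE}\\
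f(h)=-\theta-\beta h+\gamma h^2=-(1-h)(\theta+\gamma h)=-h(1-h)-\theta(1-h)^2.\nonumber
\end{gather}
We write $f$ for $f(h(r))$ and $f'$ for $f'(h(r))=h-\beta(1-h)$. A dot denotes $r\frac d{dr}$. We put
\[
w=\frac{\dot h}h,\qquad y=2-w,\qquad\alpha=\lim_{r\to0}\frac{h(r)}{r^2}.
\]
Unless otherwise stated, $\rho$ is finite.

By \cite[Theorem 1.1, Proposition 2.2, Corollary 2.3]{ODE}, $h$ is the only non-negative solution of \eqref{ODE} and minimizes the energy among non-negative profiles. Moreover $\alpha>0$, and $0<h<1$, $0\le w<2$ on $(0,\rho)$. Also $w(\rho)>0$, since $h'(\rho)=0$ would give $h''(\rho)>0$ and hence $h>1$ near $\rho$. Equation \eqref{ODE} reads
\begin{equation}\label{weq}
\dot w=(2-w)(w+3)+r^2f .
\end{equation}

For $\rho=+\infty$, the first inequality below is contained in \cite[Lemma 4.2]{ODE}.

\begin{lemma}\label{lem:profile}
On $(0,\rho)$ we have
\begin{equation}\label{basic}
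w\ge2(1-h),\qquad r^2\le\frac{33h}{1-h^3}\le\frac{11}{1-h}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: The bound on $w$.} Let $\varphi=w-2(1-h)$ and $\Gamma=-r^2f/(14h-8h^2)$. By \eqref{weq}, $\dot\varphi=(14h-8h^2)(1-\Gamma)$ wherever $\varphi=0$. Suppose that $(r_1,r_2)$ is a component of $\{\varphi<0\}$. Since $\varphi(\rho)>0$, we have $r_2<\rho$ and $\Gamma(r_2)\le1$. If $r_1>0$, then $\Gamma(r_1)\ge1$. The same holds if $r_1=0$, because $\varphi=(2\alpha-\theta/7)r^2+O(r^4)$ and $\Gamma(0)=\theta/(14\alpha)$. But on $(r_1,r_2)$,
\[
\frac{\dot\Gamma}\Gamma=2-\frac w{1-h}+w\Big(\frac{\gamma h}{\theta+\gamma h}+\frac{4h}{7-4h}\Big)>0,
\]
which is a contradiction.

\medskip\noindent{\it Step 2: A sub-solution.} Define $k(r)\in(0,1)$ by $r^2=33k/(1-k^3)$, and put $X=k^3$. Then $W=\dot k/k=2(1-X)/(1+2X)$ satisfies
\[
(2-W)(W+3)-\dot W=\frac{6X(11+8X+8X^2)}{(1+2X)^3}.
\]
As $-r^2f(k)\ge33k^2/(1+k+k^2)$, the function $k$ is a sub-solution of \eqref{ODE} provided that
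\[
12(k+k^2+k^3)(11+8X+8X^2)\le66(1+2X)^3 .
\]
This follows from $5+44X-12(k+k^2+k^3)=(2k-1)^2(8k+5)\ge0$ and
\[
66(1+2X)^3-(5+44X)(11+8X+8X^2)=(11-128X+400X^2)+176X^3>0 .
\]
The comparison principle \cite[Proposition 3.5(i)]{ODE} says that a sub-solution with values in $[0,1]$, for which $k/r^2$ has a limit at $0$, lies below $h$. This gives the first bound on $r^2$. The second follows from $1+h+h^2\ge3h$.
\end{proof}

Logarithmic variations of $h$ are governed by the operator
\[
\cJ\phi=\frac1{r^2h^2}(r^2h^2\phi')'-hf'\phi ,
\]
acting on smooth even functions. Dilating \eqref{ODE} gives $\cJ w=2f$, which is negative on $[0,\rho)$. Since $w>0$ on $[0,\rho]$, we obtain for every $r_0\le\rho$
\begin{equation}\label{MP}
\cJ\phi\le0\text{ on }[0,r_0),\quad\phi(r_0)\ge0\qquad\Longrightarrow\qquad\phi\ge0\text{ on }[0,r_0],
\end{equation}
because $\phi/w$ cannot have a negative minimum in $[0,r_0)$.

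Let $\hat h(r;\theta,\alpha)$ be the solution of the differential equation in \eqref{ODE} with $\hat h\sim\alpha r^2$ at $0$. The quotient $\hat h/r^2$ solves a regular radial initial value problem in $\RR^7$, so it is analytic in $(r^2,\theta,\alpha)$. The function $j=\alpha\,\partial_\alpha\log\hat h$ satisfies $\cJ j=0$ and $j(0)=1$. By \eqref{MP} applied to $-j$, it is positive on $[0,\rho]$. The implicit function theorem and uniqueness now show that $\alpha$ and $h$ are analytic in $(\theta,\rho)$. They extend analytically across $\theta=\frac12$, and
\begin{equation}\label{alpharho}
\frac\rho\alpha\,\partial_\rho\alpha=-\frac{w(\rho)}{j(\rho)}<0 .
\end{equation}
As $\rho\to+\infty$, $\alpha$ decreases to a limit, which is at least $1/33$ by \eqref{basic}. So $h$ converges locally uniformly to a solution that satisfies \eqref{basic}. By uniqueness, this is the profile $h_\infty$ of the hedgehog on $\RR^3$.

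\subsection{Dependence on the temperature}

Fix $\rho$ and let $\chi=\partial_\theta\log h$. Then
\begin{equation}\label{chieq}
\cJ\chi=-(1-h)^2,\qquad\chi(\rho)=0 .
\end{equation}

\begin{lemma}\label{lem:chi}
The functions $\chi/w$ and $\chi$ are non-negative and non-increasing, and
\begin{equation}\label{chibound}
\chi\le(1-h)(2-h)+\frac5{16}w\le\frac{21}8 .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: Monotonicity.} The function $P=r^2h^2w^2(\chi/w)'$ vanishes at $0$ and satisfies
\[
P'=2r^2h^2w|f|\Big(\frac\chi w-\frac{1-h}{2(\theta+\gamma h)}\Big).
\]
Suppose that $(r_1,r_2)$ is a component of $\{P>0\}$. The last bracket is positive at some point of this interval, and it is increasing there. Thus $P$ increases from that point on, and $r_2=\rho$. It follows that $\chi(\rho)>0$, which is false. Hence $\chi/w$ is non-increasing, and so $\chi\ge0$.

The same argument applies to $P=r^2h^2\chi'$, for which $P'=r^2h^2[hf'\chi-(1-h)^2]$. Indeed, where this bracket is positive we have $f'>0$ and $\chi>0$, so it stays positive as long as $\chi$ increases.

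\medskip\noindent{\it Step 2: The upper bound.} For $\phi=(1-h)(2-h)$, equation \eqref{ODE} gives
\[
-\cJ\phi=\frac{6h}{r^2}\big[(1-h)w^2+3-2h\big]-(2-\theta)h(1-h)^2 .
\]
Using \eqref{basic} and $-\cJ w\ge2h(1-h)$, we find
\begin{align*}
-\frac{11\,\cJ(\phi+\frac5{16}w-\chi)}{1-h}
&\ge2(1+h+h^2)\big[4(1-h)^3+3-2h\big]+\frac{55}8h-11(1-h)(1+2h)\\
&=\Big(3-\frac{145}8h+28h^2\Big)+4h^2(1-h)(1-2h+2h^2)>0 .
\end{align*}
Now apply \eqref{MP}.
\end{proof}

By \eqref{chieq}, $\chi''(0)=-\frac17$. We may therefore define on $(0,\rho)$
\begin{equation}\label{LsM}
\Lambda=2(\chi(0)-\chi)>0,\qquad\sigma=-\frac{\dot\chi}\Lambda\ge0,\qquad\cM=3\beta r^2h+\frac{3r^2h(2-\beta\chi)}\Lambda .
\end{equation}
These quantities will appear when the second variation is differentiated in $\theta$.

\begin{lemma}\label{lem:M}
Where $h\ge\frac13$ we have $\cM\ge\frac32+15y$. Where $h\le\frac13$ we have
\[
\sigma\ge\frac{5-13h}6,\qquad5\sigma+\cM\ge\frac56(5-13h)+h\Big(45y+48h-\frac{45}4\Big).
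\]
\end{lemma}

\begin{proof}
{\it Step 1: Bounds on $y$, $\Lambda$ and $\sigma$.} The bounded functions $Y=y/r^2$ and $Z=-\chi'/r$ satisfy
\[
\dot Y+(w+5)Y=|f|,\qquad\dot Z+(2w+3)Z=g:=(1-h)^2+\beta h(1-h)\chi-h^2\chi .
\]
So $Y(r)$ and $Z(r)$ are weighted averages over $(0,r)$ of $|f|/(w+5)$ and $g/(2w+3)$, respectively. By \eqref{basic} and \eqref{chibound},
\begin{gather*}
|f|\le\frac{1-h^2}2\le\frac3{40}(7-2h)\le\frac3{40}(w+5),\\
g\le(1-h)^2+\frac83h(1-2h)_+\le\frac{7-4h}6\le\frac{2w+3}6 .
\end{gather*}
Since $\Lambda=2\int_0^rsZ\,ds$, it follows that
\begin{equation}\label{yL}
3r^2\ge40y,\qquad\Lambda\le\frac{r^2}6,\qquad\sigma\ge6Z .
\end{equation}
If $h\le\frac13$, then $g\ge1-2h-\frac{13}8h^2>0$, and this lower bound decreases with $r$. As $2w+3\le7$, we get $\sigma\ge\frac67(1-2h-\frac{13}8h^2)\ge\frac16(5-13h)$.

\medskip\noindent{\it Step 2: We show that, with $T=40\beta hy+18h(2-\beta\chi)$,}
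\begin{equation}\label{MT}
\cM\ge T\ \text{ if }h\ge\tfrac13,\qquad5\sigma+\cM\ge\tfrac56(5-13h)+T\ \text{ if }h\le\tfrac13 .
\end{equation}
Where $\beta\chi\le2$, this follows from Step 1. Suppose that $\beta\chi(r)>2$. Then $h(r)<\frac14$ by \eqref{chibound}. On $(0,r)$ we also have $\beta\chi>2$, so $g\ge1-\frac{29}8h^2\ge1-h(r)$ there. Consequently, at $r$ we have $\sigma\ge\frac67(1-h)$ and $\Lambda\ge\frac3{28}r^2$. Since $2-\beta\chi\ge-\frac58$,
\[
5\sigma+\cM\ge\frac{30}7(1-h)+40\beta hy+28h(2-\beta\chi)\ge\frac{30}7(1-h)-\frac{25}4h+T,
\]
which implies \eqref{MT}.

\medskip\noindent{\it Step 3: Conclusion.} By \eqref{chibound},
\[
T=h\big[36(1-\beta)+\beta\big(40y+18(2-\chi)\big)\big]\ge h\min\Big\{36,\ 45y+54h-18h^2-\frac{45}4\Big\}.
\]
Recall that $0\le y\le2h$. If $h\ge\frac13$, the right-hand side is at least $\frac32+15y$. If $h\le\frac13$, it is at least $h(45y+48h-\frac{45}4)$, because the last bracket is less than $36$.
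\end{proof}

\subsection{Dependence on the radius}

Fix $\theta$ and write $h(r)=\alpha^{1/2}U(\alpha^{1/4}r)$, so that $U(s)\sim s^2$ at the origin. At fixed $s$ we have $\alpha\,\partial_\alpha U=\psi U$, where $\psi=j-\frac14w-\frac12$ is evaluated at $r=\alpha^{-1/4}s$. This function solves
\begin{equation}\label{psieq}
\cJ\psi=\tfrac12(\theta+\gamma h^2),\qquad\psi(0)=0 .
\end{equation}

\begin{lemma}\label{lem:psi}
On $(0,\rho]$ we have $\psi>0$ and
\begin{equation}\label{psibound}
\gamma h(3-4h)\psi<\tfrac12(\theta+\gamma h^2).
\end{equation}
Moreover, $\alpha^{1/4}\rho$ is increasing in $\rho$.
\end{lemma}

\begin{proof}
By \eqref{psieq}, $\psi>0$ near $0$, and
\begin{equation}\label{psiint}
\psi(r)=\int_0^r\!\int_0^t\frac{s^2h(s)^2}{t^2h(t)^2}\Big[\frac\theta2+\frac\gamma2h^2+hf'\psi\Big](s)\,ds\,dt .
\end{equation}

\noindent{\it Step 1: If $\psi>0$ on $(0,r_0)$, then \eqref{psibound} holds at $r_0$.} We may assume that $h_0=h(r_0)<\frac34$. Set $w_0=2(1-h_0)>\frac12$ and $\Phi=\sup_{(0,r_0)}\psi/r^2$. By \eqref{basic}, $h(s)\le h(t)(s/t)^{w_0}$ for $s\le t\le r_0$. Since $f'(h)/h$ is non-decreasing, the bracket in \eqref{psiint} is at most
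\[
\frac\theta2+\frac\gamma2h_0^2\Big(\frac s{r_0}\Big)^{2w_0}+r_0^2h_0f'(h_0)_+\Phi\,\Big(\frac s{r_0}\Big)^{2+2w_0}.
\]
A term $(s/r_0)^p$ contributes at most $r^2/K_p$ to \eqref{psiint}, where $K_p=(p+2)(p+3+2w_0)$. We have $K_0=14-8h_0$, $K_{2w_0}\ge\frac{15}8K_0$ and $K_{2+2w_0}\ge4K_0$. Therefore
\[
\Big(14-8h_0-\frac14r_0^2h_0f'(h_0)_+\Big)\Phi\le\frac12\Big(\theta+\frac8{15}\gamma h_0^2\Big).
\]
It is thus enough to check that
\begin{equation}\label{tocheck}
r_0^2h_0\Big[\vartheta(3-4h_0)+\frac14f'(h_0)_+\Big]<14-8h_0,\qquad\vartheta:=\gamma\,\frac{\theta+\frac8{15}\gamma h_0^2}{\theta+\gamma h_0^2}.
\end{equation}

If $h_0\le\frac12$, then $\vartheta\le\gamma$ and $f'(h_0)\le\theta$, so the square bracket is at most $3-4h_0$. By \eqref{basic}, the left-hand side is at most $33h_0^2(3-4h_0)/(1-h_0^3)\le\frac{66}7<10$.

If $h_0\ge\frac12$, then $\vartheta\le\gamma(1-\frac{13}{15}\gamma)/(1-\frac34\gamma)\le\frac58$, since $416\gamma^2-705\gamma+300>0$. Also $f'(h_0)\le h_0$ and $r_0^2\le11/(1-h_0)$. So \eqref{tocheck} follows from
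\[
8(14-8h_0)(1-h_0)-11h_0(15-18h_0)=112-341h_0+262h_0^2>0 .
\]
Both quadratics have negative discriminant.

\medskip\noindent{\it Step 2: Conclusion.} We have $-f'\le\gamma(3-4h)_+$. By Step 1, the bracket in \eqref{psiint} is positive as long as $\psi$ is, so $\psi$ has no zero in $(0,\rho]$. Finally, \eqref{alpharho} gives $\rho\,\partial_\rho\log(\alpha^{1/4}\rho)=(\psi(\rho)+\frac12)/j(\rho)>0$.
\end{proof}

\section{Monotonicity and stability}\label{sec:mono}

\subsection{Reduction to one mode}\label{sec:modes}

For $V\in H^1_0(B_\rho;\cS_0)$, write $V_0=V\cdot N$, $V_1=\Pi_1V$ and $V_2=\Pi_2V$. Since $H$ is a critical point, $\cE_\rho(V):=\cF[H+V]-\cF[H]$ equals
\begin{multline}\label{excess}
\int\Big[\frac12|\nabla V|^2+\frac{\gamma h^2-\theta}2|V|^2-\beta h\Big(V_0^2+\frac12|V_1|^2-|V_2|^2\Big)\\
-\frac{\beta\sqrt6}3\tr(V^3)+\frac\gamma4\big(2hV_0+|V|^2\big)^2\Big]dx .
\end{multline}
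Hence, with $f_0=f+hf'$, $f_1=f$ and $f_2=f+3\beta h$,
\[
\cQ_\rho(V)=\int\big[|\nabla V|^2+f_0V_0^2+f_1|V_1|^2+f_2|V_2|^2\big]dx .
\]
By Appendix \ref{app:modes}, $\cQ_\rho$ is an orthogonal sum of copies of the forms
\[
q_k[z]=\int_0^\rho\Big[r^2|z'|^2+A_kz\cdot z+r^2\sum_{i=0}^2f_iz_i^2\Big]dr,\qquad k\ge0,
\]
and of their restrictions to $\{z_0=0\}$. Each occurs $2k+1$ times. Here $z=(z_0,z_1,z_2)$ and
\begin{equation}\label{Ak}
A_k=\begin{pmatrix}\mu+6&-2\sqrt{3\mu}&0\\-2\sqrt{3\mu}&\mu+4&-2\sqrt{\mu-2}\\0&-2\sqrt{\mu-2}&\mu-2\end{pmatrix},\qquad\mu=k(k+1).
\end{equation}
The components $z_i$ with $i>k$ are omitted. The form domain is the completion of $C_c^\infty(0,\rho)$ for the norm $\|rz'\|_{L^2}$, which controls $\|z\|_{L^2}$ by Hardy's inequality.

From \eqref{ODE} we obtain
\[
-(r^2h'')'+(8+r^2f_0)h'=\frac{12}wh',\qquad-\Big(r^2\Big(\frac hr\Big)'\Big)'+(6+r^2f)\frac hr=2w\,\frac hr .
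\]
For scalar $\phi\in C_c^\infty(0,\rho)$ this gives the Hardy decompositions
\begin{align}
\int\big[r^2\phi'^2+(8+r^2f_0)\phi^2\big]&=\int\Big[r^2h'^2\,\big|(\phi/h')'\big|^2+\frac{12}w\phi^2\Big],\label{H0}\\
\int\big[r^2\phi'^2+(6+r^2f)\phi^2\big]&=\int\Big[h^2\,\big|(r\phi/h)'\big|^2+2w\phi^2\Big].\label{H1}
\end{align}
By density they hold with $\ge$ on the form domain. Define
\[
\lambda(\theta,\rho)=\min\Big\{q_2[z]:\int_0^\rho r^2|z|^2dr=1\Big\}.
\]

\begin{lemma}\label{lem:mode}
The eigenvalue $\lambda$ is simple and analytic in $(\theta,\rho)$. The hedgehog is strictly stable if $\lambda>0$ and unstable if $\lambda<0$. If $\lambda=0$, it is stable and the kernel is as in Theorem \ref{thm:stab}(iii).
\end{lemma}

\begin{proof}
The matrix $A_2$ is irreducible, with non-positive off-diagonal entries. Replacing $z_i$ by $|z_i|$ and using the strong maximum principle, we see that the components of a minimizer have one strict common sign on $(0,\rho)$. So $\lambda$ is simple. After rescaling to $(0,1)$ the potentials are bounded and analytic in the parameters. Hence $\lambda$ and its eigenfunction are analytic.

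By \eqref{H0} and $w\le2$, we have $q_0\ge4\int z_0^2$. For $k=1$, write $z_0=h'\xi$ and $z_1=\sqrt6\,h\eta/r$. Then
\[
q_1\ge\int\Big[r^2h'^2\xi'^2+6h^2\eta'^2+\frac{12hh'}r(\xi-\eta)^2\Big],
\]
which is positive for $z\ne0$ because $z(\rho)=0$. For $\mu\ge6$, the derivative of \eqref{Ak} in $\mu$ is the identity minus a matrix of norm $(\frac3\mu+\frac1{\mu-2})^{1/2}<1$. Thus $A_k>A_2$ for $k\ge3$. Finally, no minimizer for $\lambda$ has $z_0=0$.

So if $\lambda\ge0$, all the summands other than the five copies of $q_2$ are positive. If $\lambda>0$, coercivity follows by compactness. If $\lambda=0$, write the eigenfunction as $(v_0,\sqrt2v_1,\sqrt2v_2)$. By Appendix \ref{app:modes}, the kernel is given by \eqref{kernel}.

The maps $V_E$ solve the linearized equation, so they are smooth. By equivariance, $V_E(0)$ is a fixed multiple of $E$, so the $v_i$ have a common value at $0$. The radial function $\bar v=v_0+2v_1+2v_2\ge0$ satisfies $\Delta\bar v=f_0v_0+2f_1v_1+2f_2v_2\le C\bar v$. By the strong maximum principle the common value is positive, and we normalize it to $1$.
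\end{proof}

\subsection{Monotonicity in the temperature}

\begin{proposition}\label{prop:theta}
If $\lambda(\theta,\rho)=0$, then $\partial_\theta\lambda(\theta,\rho)<0$.
\end{proposition}

\begin{proof}
{\it Step 1: Differentiating the form.} Fix $\xi,\eta,\zeta\in C_c^\infty(0,\rho)$, independent of $\theta$, and set
\begin{equation}\label{transport}
z=\frac1\alpha\Big(\frac{h'}{\sqrt2}\,\xi,\ \frac hr\,\eta,\ \frac hr\,\zeta\Big).
\end{equation}
By \eqref{H0} and \eqref{H1},
\begin{multline*}
q_2[z]=\int\frac{h^2}{\alpha^2r}\Big[\frac{w^2}2\dot\xi^2+\dot\eta^2+\dot\zeta^2+(2w^2+6w)\xi^2-12w\xi\eta\\
+(4+2w)\eta^2-8\eta\zeta+(2w-2+3\beta r^2h)\zeta^2\Big]\frac{dr}r .
\end{multline*}
In the notation \eqref{LsM},
\[
-\partial_\theta\log\frac{h^2}{\alpha^2}=\Lambda,\qquad-\partial_\theta w=\sigma\Lambda,\qquad-\partial_\theta(\beta h)=h(2-\beta\chi).
\]
With the weight $\omega=\Lambda h^2/(\alpha^2r)$ we therefore get
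\begin{multline*}
-\frac d{d\theta}q_2[z]=\int\omega\Big[\Big(\frac{w^2}2+\sigma w\Big)\dot\xi^2+\dot\eta^2+\dot\zeta^2+\big\{(2w^2+6w)\xi^2-12w\xi\eta\big\}\\
+\sigma\big\{(4w+6)\xi^2-12\xi\eta\big\}+(4+2w+2\sigma)\eta^2-8\eta\zeta+(2w-2+2\sigma+\cM)\zeta^2\Big]\frac{dr}r .
\end{multline*}
We discard the term in $\dot\xi^2$. The two expressions in braces are at least $-\frac{18w}{w+3}\eta^2$ and $-\frac{18}{2w+3}\eta^2$.

\medskip\noindent{\it Step 2: A Hardy inequality.} We have $\dot\omega/\omega=2w-1+2\sigma$. For any $C^1$ function $\nu$, expanding $\int\omega(\dot\phi+\nu\phi)^2\frac{dr}r\ge0$ gives
\[
\int\omega\,\dot\phi^2\,\frac{dr}r\ge\int\omega\big[\dot\nu+(2w-1+2\sigma)\nu-\nu^2\big]\phi^2\,\frac{dr}r .
\]
For $\phi=\zeta$ we take $\nu=\frac32$. For $\phi=\eta$ we let $\ell=1-\chi/\chi(0)\in[0,1]$ and take
\[
\nu=1\ \text{ if }\ell\le\frac12,\qquad\nu=\ell+\frac1{4\ell}\ \text{ if }\ell\ge\frac12 .
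\]
Then $1\le\nu\le\frac54$. Since $\dot\ell=2\sigma\ell$, we have $\dot\nu+2\sigma\nu=2\sigma\max\{1,2\ell\}$. We arrive at
\begin{equation}\label{keyineq}
-\frac d{d\theta}q_2[z]\ge\int\Lambda\big(\Psi_1z_1^2-8z_1z_2+\Psi_2z_2^2\big)\,dr,
\end{equation}
where
\begin{gather*}
\Psi_1=P_\nu+\sigma\Big(2+2\max\{1,2\ell\}-\frac{18}{2w+3}\Big),\qquad\Psi_2=\frac{17}4-5y+5\sigma+\cM,\\
P_\nu=4+2w+(2w-1)\nu-\nu^2-\frac{18w}{w+3}.
\end{gather*}

\medskip\noindent{\it Step 3: We show that $\Psi_1,\Psi_2>0$ and $\Psi_1\Psi_2>16$ on $(0,\rho)$.} Since $\chi/w$ is non-increasing, $w\ge2(1-\ell)$. Hence the coefficient of $\sigma$ in $\Psi_1$ is non-negative. This is clear for $\ell\le\frac12$, and for $\ell\ge\frac12$ it follows from
\[
(2+4\ell)(7-4\ell)-18=4(1-\ell)(4\ell-1)\ge0 .
\]
By concavity in $\nu$, $P_\nu$ is at least the smaller of
\[
P_1=\frac{14-12y+4y^2}{5-y},\qquad P_{5/4}=\frac{239-235y+72y^2}{16(5-y)} .
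\]
On $[0,2]$ both are positive and at least $\frac{14}5-2y$.

\smallskip\noindent{\it Case $h\ge\frac13$.} Lemma \ref{lem:M} gives $4\Psi_2\ge23+40y$. The claim follows because the two polynomials
\begin{align*}
(5-y)\big[(23+40y)P_1-64\big]&=2+4y(87-97y+40y^2),\\
16(5-y)\big[(23+40y)P_{5/4}-64\big]&=320y(3y-4)^2+(377+59y-64y^2)
\end{align*}
are positive on $[0,2]$.

\smallskip\noindent{\it Case $h\le\frac13$.} Now $w\ge\frac43$, so the coefficient of $\sigma$ in $\Psi_1$ is at least $\frac45$. Lemma \ref{lem:M} gives
\[
15\Psi_1\ge52-26h-30y,\qquad12\Psi_2\ge101-265h+576h^2+60(9h-1)y .
\]
We must show that the right-hand sides are positive, with product larger than $2880$. They are affine in $y\in[0,2h]$, so it suffices to do this at the two endpoints. At $y=0$ they exceed $42$ and $70$. At $y=2h$ the first is positive, and
\begin{multline*}
(52-86h)(101-385h+1656h^2)-2880\\
=(6h-1)^2(1993-3956h)+(379-834h+2h^2)>0 .
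\end{multline*}

\medskip\noindent{\it Step 4: Conclusion.} Under \eqref{transport}, a change of $\theta$ multiplies each $z_i$ by a positive function that is smooth in $\theta$ and in $r\in[0,\rho]$. So the left-hand side of \eqref{keyineq} is a bounded quadratic form in $z$. By density and Fatou's lemma, \eqref{keyineq} holds on the form domain.

Take for $z$ the normalized eigenfunction at the given value of $\theta$, and transport it by \eqref{transport}. The non-negative function $q_2[z]-\lambda\int r^2|z|^2$ of $\theta$ vanishes at this value. Since $\lambda=0$ there, we get $\partial_\theta\lambda=\frac d{d\theta}q_2[z]<0$.
\end{proof}

\subsection{Monotonicity in the radius}

Fix $\theta$ and $\rho_0$, and let $0\ne V\in H^1_0(B_{\rho_0};\cS_0)$ be extended by zero. For $\rho\ge\rho_0$ set
\[
V^\rho(x)=\varepsilon^2V(\varepsilon x),\qquad\varepsilon=\big(\alpha(\rho)/\alpha(\rho_0)\big)^{1/4}.
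\]
The last assertion of Lemma \ref{lem:psi} shows that $V^\rho\in H^1_0(B_\rho;\cS_0)$.

\begin{proposition}\label{prop:rho}
(i) The function $\rho\mapsto\alpha^{-3/4}\cQ_\rho(V^\rho)$ has negative derivative on $[\rho_0,+\infty)$. In particular, $\partial_\rho\lambda<0$ wherever $\lambda=0$.

(ii) If $H+V$ is a critical point of $\cF$ on $B_{\rho_0}$, then $\rho\mapsto\alpha^{-3/4}\cE_\rho(V^\rho)$ has negative right derivative at $\rho_0$.
\end{proposition}

\begin{proof}
{\it Step 1: The derivative.} We have $V^\rho(x)=\alpha^{1/2}W(\alpha^{1/4}x)$, with $W$ independent of $\rho$. After a change of variables, $\alpha^{-3/4}\cE_\rho(V^\rho)$ is the integral \eqref{excess} with $(V,h,\theta,\beta,\gamma)$ replaced by $(W,U,\alpha^{-1/2}\theta,\beta,\alpha^{1/2}\gamma)$. We differentiate, change variables back, and write $V$ for $V^\rho$. The derivative is
\begin{equation}\label{dE}
\alpha^{-7/4}\,\partial_\rho\alpha\int\Big[\frac{\theta+\gamma h^2}4|V|^2+\frac\gamma8\big(2hV_0+|V|^2\big)^2+\gamma h\psi\,\Theta\Big]dx,
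\end{equation}
where, with $\kappa=\beta/\gamma\in[0,1]$ and $t=h+V_0$,
\[
\Theta=(t+2h-\kappa)V_0^2+\Big(t-\frac\kappa2\Big)|V_1|^2+(t+\kappa)|V_2|^2 .
\]
By \eqref{alpharho} and Lemma \ref{lem:psi}, \eqref{dE} is negative as soon as
\begin{equation}\label{Theta}
\Theta\ge-\Big(\frac32-2h\Big)_+|V|^2 .
\end{equation}

\medskip\noindent{\it Step 2: Proof of (i).} We keep only the terms that are quadratic in $V$. In $\Theta$ this amounts to setting $t=h$. The coefficients become $3h-\kappa$, $h-\frac\kappa2$ and $h+\kappa$, so \eqref{Theta} holds. The assertion on $\lambda$ follows by taking $V=V_E$ and using $V^\rho$ as a test map.

\medskip\noindent{\it Step 3: Proof of (ii).} We prove \eqref{Theta} from the bounds of Lemma \ref{lem:hull} for $Q=H+V$. They say that $t^2+|V_1|^2+|V_2|^2\le1$ and that, if $\kappa\ge\frac12$,
\begin{equation}\label{hull}
t\ge-\frac12,\qquad|V_1|^2\le\frac23\Big(t+\frac12\Big)\big(1-t+\sqrt3\,|V_2|\big).
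\end{equation}

Assume first that $h\le\frac34$. Put $\tilde\Theta=\Theta+(\frac32-2h)|V|^2$ and $\delta=(2h-1-t)_+$. Then $\delta\le1-t$. Also $\delta(1-t)\le V_0^2$, because
\[
(h-t)^2-(2h-1-t)(1-t)=(1-h)^2 .
\]
If $\kappa\le\frac12$, then
\[
\tilde\Theta\ge(1+t)V_0^2-\delta\big(|V_1|^2+|V_2|^2\big)\ge(1+t)\big[V_0^2-\delta(1-t)\big]\ge0 .
\]
If $\kappa\ge\frac12$, then \eqref{hull} gives
\begin{align*}
\tilde\Theta&\ge\Big(t+\frac12\Big)\big(V_0^2+|V_2|^2\big)-\delta|V_1|^2\\
&\ge\Big(t+\frac12\Big)\Big[V_0^2-\frac23\delta(1-t)-\frac13\delta^2+\Big(|V_2|-\frac\delta{\sqrt3}\Big)^2\Big]\ge0 .
\end{align*}

Now let $h\ge\frac34$. If $t\ge\frac12$, all three terms of $\Theta$ are non-negative. If $t<\frac12$, keep $t,V_1,V_2$ fixed and regard $h$ as a free variable. For every $\kappa$ we have $t+\frac32-\kappa\ge0$, so $(t+2h-\kappa)(h-t)^2$ is increasing for $h\ge\frac34$. Thus $\Theta$ is at least its value at $h=\frac34$, which we have just shown to be non-negative.
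\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By Poincar\'e's inequality, $\lambda>0$ for small $\rho$. By Proposition \ref{prop:rho}(i), $\lambda(\theta,\cdot)$ has at most one zero $\rho_s(\theta)$ and is negative beyond it. Set $\rho_s=+\infty$ if there is no zero. By Proposition \ref{prop:theta}, if $\lambda(\theta,\rho)\le0$ then $\lambda(\theta',\rho)<0$ for all $\theta'\in(\theta,\frac12]$. So the set $I=\{\theta:\rho_s(\theta)<+\infty\}$, which is relatively open, is empty or of the form $(\theta_*,\frac12]$.

We claim that the hedgehog on $\RR^3$ is unstable exactly when $\theta\in I$. If it is unstable, a compactly supported negative direction remains negative on large balls, since $h\to h_\infty$. Conversely, suppose that $\cQ_{\rho_0}(V)<0$ with $V\in C_c^\infty(B_{\rho_0};\cS_0)$. We let $\rho\to+\infty$ in Proposition \ref{prop:rho}(i). As $\alpha$ has a positive limit, $V^\rho$ converges to a dilation of $V$, which is a negative direction on $\RR^3$.

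It now follows from \eqref{known} that $I=(\theta_*,\frac12]$ with $0<\theta_*<\frac12$. By the implicit function theorem, $\rho_s$ is analytic on $I$ and $\rho_s'<0$. Moreover $\rho_s\to+\infty$ as $\theta\downarrow\theta_*$, since otherwise $\lambda(\theta_*,\cdot)$ would have a zero.

Let $a_*^2$ correspond to $\theta_*$, and set $R_s=\rho_s(\theta)/m$. Both $\theta$ and $m$ increase with $a^2$, and $m\to+\infty$. So $R_s$ decreases strictly from $+\infty$ to $0$. Lemma \ref{lem:mode} completes the proof.
\end{proof}

\section{Minimizing properties}\label{sec:min}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Fix $\theta$ and set $e(\rho)=\alpha^{-3/4}\min\cE_\rho\le0$. The minimum is attained, by the direct method. Rescaling to the unit ball shows that $\rho^{-1}\min\cF$ is a concave function of $\rho^2$. Hence $e$ is continuous. Let $\mathcal B$ be the set of radii at which $\cF$ has a minimizer different from $H$, and let $\rho_m=\inf\mathcal B$, with $\inf\emptyset=+\infty$. The Hessian of the potential is bounded below, so $\cF$ is strictly convex for small $\rho$. Thus $\rho_m>0$.

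\medskip\noindent{\it Step 1: If $\rho_0\in\mathcal B$ and $\rho_1>\rho_0$, then $e(\rho_1)<e(\rho_0)$.} By Proposition \ref{prop:rho}(ii), $e$ takes strictly smaller values immediately to the right of any point of $\mathcal B$. So the minimum of $e$ on $[\rho_0,\rho_1]$ is less than $e(\rho_0)\le0$. Any point where it is attained belongs to $\mathcal B$, and must therefore be $\rho_1$.

Consequently $e<0$ on $(\rho_m,+\infty)$. For $\rho<\rho_m$ the hedgehog is the only minimizer, and by continuity it is a minimizer at $\rho_m$. An unstable hedgehog is not minimizing, so $\rho_m\le\rho_s$. This proves (i) with $R_m=\rho_m/m$.

\medskip\noindent{\it Step 2: The whole space.} If $\rho_m=+\infty$, we let $\rho\to+\infty$ in the inequality $\cE_\rho(V)\ge0$, for each compactly supported $V$. This shows that $H_\infty=h_\infty N$ is minimizing.

Suppose that $\rho_m<+\infty$. Step 1 and $\alpha\ge1/33$ give $\epsilon_0>0$ such that, for large $\rho$, a minimizer $Q_\rho$ and the hedgehog $H_\rho$ on $B_\rho$ satisfy
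\[
\cF[Q_\rho]\le\cF[H_\rho]-\epsilon_0 .
\]
Add a constant to the potential so that its minimum is zero, and recall that $1-h_\infty\le11/r^2$. Consider a shell of unit width adjacent to $\partial B_\rho$. A radial profile within $O(\rho^{-2})$ of $1$ has energy at least $12\pi-O(\rho^{-2})$ there. If it is also affine, its energy is $12\pi+O(\rho^{-2})$.

Replace $h_\infty$ on $(\rho-1,\rho)$ by the affine function from $h_\infty(\rho-1)$ to $1$. Since $H_\rho$ is minimizing among non-negative profiles, we get
\[
\cF[H_\rho]\le\cF[H_\infty;B_\rho]+O(\rho^{-2}).
\]
Next extend $Q_\rho$ to $B_{\rho+1}$ by the affine profile from $1$ to $h_\infty(\rho+1)$. The extension equals $H_\infty$ on $\partial B_{\rho+1}$, and its energy is at most $\cF[H_\infty;B_{\rho+1}]-\epsilon_0+O(\rho^{-2})$. So $H_\infty$ is not minimizing.
\end{proof}

\section{Existence of ring and split-core solutions}\label{sec:bif}

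Let $\theta\in(\theta_*,\frac12]$ and $\rho=\rho_s(\theta)$. Let $V=V_E$ be the kernel element with $E=N(e_3)$. By \eqref{excess},
\begin{equation}\label{cubic}
\cE_\rho(tV)=\mathcal C(\theta)\,t^3+O(t^4),\qquad\mathcal C(\theta)=\int\Big[\gamma hV_0|V|^2-\frac{\beta\sqrt6}3\tr(V^3)\Big]dx .
\end{equation}

\begin{lemma}\label{lem:cubic}
The zeros of $\mathcal C$ in $(\theta_*,\frac12]$ can accumulate only at $\theta_*$.
\end{lemma}

\begin{proof}
The profile, the radius $\rho_s$ and the eigenfunction are analytic in $\theta$ and extend analytically across $\frac12$. The same is then true of $\mathcal C$, so it suffices to show that $\mathcal C(\frac12)\ne0$.

Let $\theta=\frac12$, so that $\beta=0$. We have
\[
E\cdot N=\tfrac12(3n_3^2-1),\qquad|\Pi_1E|^2=3n_3^2(1-n_3^2),\qquad|\Pi_2E|^2=\tfrac34(1-n_3^2)^2 .
\]
Integration over spheres gives
\[
\mathcal C(\tfrac12)=\frac{4\pi}{35}\int_0^\rho r^2h\,v_0\,(v_0^2+v_1^2-2v_2^2)\,dr .
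\]
Put $d_1=v_1-v_0$, $d_2=v_2-v_1$ and $L\phi=-(r^2\phi')'+(6+r^2f)\phi$. The Euler--Lagrange equations of $q_2$ yield
\[
Ld_1+12d_1-4d_2=r^2h^2v_0>0,\qquad Ld_2+2d_2-6d_1=0 .
\]
We test these with $-3d_1^-$ and $-2d_2^-$, where $d^-=\max\{-d,0\}$, and use \eqref{H1}. This gives
\[
\int_0^\rho\Big[6w(d_1^-)^2+4w(d_2^-)^2+(6d_1^--2d_2^-)^2\Big]dr\le0 .
\]
Hence $v_0\le v_1\le v_2$. The first equation shows that the three functions are not all equal. So $\mathcal C(\frac12)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bif}]
{\it Step 1: The branch.} We rescale to the unit ball and regard $\rho$ as a parameter in the Euler--Lagrange equation. We work with $C^{4,1/2}$ maps satisfying $Q(\mathcal Rx)=\mathcal RQ(x)\mathcal R^t$ for all $\mathcal R\in O(3)$ with $\mathcal Re_3=\pm e_3$. In this class the linearization at $\rho_s$ is a symmetric Fredholm operator of index zero, with kernel $\RR V$. Its simple eigenvalue crosses zero with non-zero speed, by Proposition \ref{prop:rho}(i). The Crandall--Rabinowitz theorem \cite{CR} therefore gives a smooth curve of solutions with $\rho(0)=\rho_s$ and
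\[
Q_t=H_{\rho(t)}+tV+O(t^2)\quad\text{in }C^4 .
\]
Testing the equation with $V$ at order $t^2$ gives
\begin{equation}\label{slope}
\rho'(0)\,\partial_\rho\lambda\int|V|^2+3\,\mathcal C(\theta)=0 .
\end{equation}

\medskip\noindent{\it Step 2: The defect set.} The largest eigenvalue of $H(x)$ exceeds the others by at least a constant times $|x|^2$. So the defect set of $Q_t$, which contains its zeros, lies in a ball of radius $O(\sqrt{|t|})$. Put $x=\sqrt{|t|/\alpha}\,X$. Since $V(0)=E$, as $t\to0^\pm$ we have
\[
\sqrt{2/3}\,Q_t/|t|\to X\otimes X\pm e_3\otimes e_3\quad\text{in }C^4_{\rm loc},\text{ modulo multiples of }Id .
\]
By symmetry it suffices to consider $X=(p,0,q)$ with $p\ge0$, where $e_2$ is an eigenvector. After subtracting its eigenvalue times $Id$, we are left with a block on the plane spanned by $e_1,e_3$. The symmetries force this block to have the form
\[
\begin{pmatrix}p^2G_1&pq\,G_2\\pq\,G_2&G_3\end{pmatrix},\qquad G_1,G_2\to1,\quad G_3\to q^2\pm1\quad\text{in }C^1_{\rm loc}.
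\]

If $p>0$, the block has a positive eigenvalue. So $X$ is a defect point exactly when the block is scalar, that is, when $q=0$ and $p^2G_1=G_3$. For small $t>0$ there is exactly one such $p$, close to $1$, and $Q_t\neq0$ there. For small $t<0$ there is none.

If $p=0$, then $X$ is a defect point exactly when $G_3\le0$, and a zero of $Q_t$ exactly when $G_3=0$. For small $t>0$ neither happens. For small $t<0$ we get an interval close to $[-1,1]$ and its two endpoints. This proves (i).

\medskip\noindent{\it Step 3: The order of the transition.} Let $\Sigma$ be the set of $a^2>a_*^2$ for which $\mathcal C(\theta)=0$. Lemma \ref{lem:cubic} gives the stated finiteness. Let $a^2\notin\Sigma$. Then $\rho'(0)\ne0$ by \eqref{slope}. By \eqref{cubic}, $H$ is not minimizing at $\rho_s$, so $\rho_m<\rho_s$.

Finally, take minimizers on balls of radii decreasing to $\rho_m$. By Theorem \ref{thm:min} they differ from the hedgehog. By Lemma \ref{lem:hull} and elliptic estimates, after rescaling to the unit ball a subsequence converges smoothly to a minimizer at $\rho_m$. The hedgehog is strictly stable at $\rho_m$, so the implicit function theorem shows that the only nearby solutions are hedgehogs. The limit is therefore not $H$. By the uniqueness of the radial solution \cite[Theorem 1.4]{ODE}, it is not radially symmetric.
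\end{proof}

\appendix

\section{Separation of variables for $Q$-tensors}\label{app:modes}

We give a coordinate-free version of the reduction in \cite{Stab}. On the unit sphere write
\[
V=\varphi N+\frac1{\sqrt2}(n\otimes X+X\otimes n)+S,
\]
where $X$ is a tangent vector field and $S$ is a tangential, symmetric, traceless tensor field. Let $D$ be the covariant derivative, and let $^\circ$ denote the symmetric traceless part on the tangent plane. For a unit tangent vector $e$,
\begin{equation}\label{grad}
|\partial_eV|^2=(D_e\varphi-\sqrt3\,X\cdot e)^2+|D_eX+\sqrt3\,\varphi e-\sqrt2\,Se|^2+|D_eS+\sqrt2\,(e\otimes X)^\circ|^2 .
\end{equation}
Summing over an orthonormal frame and integrating by parts, we find that the Dirichlet integral of $V$ on the sphere is
\begin{multline*}
\int_{\mathbb S^2}\Big[|D\varphi|^2+6\varphi^2+|DX|^2+5|X|^2+|DS|^2+2|S|^2\\
-4\sqrt3\,X\cdot D\varphi-4\sqrt2\,S\cdot DX\Big].
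\end{multline*}

Let $Y$ run through an orthonormal basis of spherical harmonics, of degree $k$ and eigenvalue $\mu=k(k+1)$. Let $J$ be the rotation by $\pi/2$ in the tangent plane, and set
\[
X_Y=\frac{DY}{\sqrt\mu}\quad(k\ge1),\qquad S_Y=\sqrt{\frac2{\mu-2}}\,(DX_Y)^\circ\quad(k\ge2).
\]
The families $\{X_Y,JX_Y\}$ and $\{S_Y,JS_Y\}$ are the standard orthonormal bases of vector and tensor harmonics. They are eigenfields of $D^*D$, with eigenvalues $\mu-1$ and $\mu-4$. Moreover $(DJX_Y)^\circ=J(DX_Y)^\circ$.

Hence the modes $(\varphi,X,S)=(z_0Y,z_1X_Y,z_2S_Y)$ and $(0,z_1JX_Y,z_2JS_Y)$ decouple, and each gives the matrix \eqref{Ak}. Finally, let $V=E$ be constant. Then $Y=E\cdot N$ has degree two. The vanishing of \eqref{grad} shows that $E$ is the mode of the first type with $z=(1,\sqrt2,\sqrt2)$. This identifies the five copies of $q_2$ with the maps of the form \eqref{kernel}.

\section{Two maximum principles for $Q$-tensors}

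Bounds of the following kind are known; see \cite{Maj2,IXZ}. We include the short proof of the version used above. Note that $\kappa=\beta/\gamma\ge\frac12$ is equivalent to $\theta/\gamma\le\frac12$.

\begin{lemma}\label{lem:hull}
Let $Q$ be a critical point of $\cF$ with $Q=N$ on $\partial B_\rho$. Then $|Q|\le1$. If $\kappa\ge\frac12$, then the matrix $\sqrt{2/3}\,Q+\frac13Id$ is positive semi-definite, and \eqref{hull} holds with $t=Q\cdot N$ and $V_i=\Pi_iQ$, $i=1,2$.
\end{lemma}

\begin{proof}
The map $Q$ is smooth. Since $\sqrt6\,\tr(Q^3)\le|Q|^3$, the equation gives $\frac12\Delta|Q|^2\ge|Q|^2f(|Q|)$. This is positive where $|Q|>1$, so $|Q|\le1$.

Let $\kappa\ge\frac12$, and let $-s$ be the minimum of $Q(x)\cdot N(e)$ over $x\in\overline{B_\rho}$ and $e\in\mathbb S^2$. Suppose that $s>\frac12$. Then the minimum is attained at an interior point, and $e$ is an eigenvector for the smallest eigenvalue of $Q$ there. So $Q=-sN(e)+S$ at that point, with $Se=0$ and $|S|^2\le3s^2$. The equation gives
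\[
0\le\Delta Q\cdot N(e)=\theta s-\beta(s^2-|S|^2)-\gamma s(s^2+|S|^2).
\]
The right-hand side is affine in $|S|^2$. It equals $s(1+s)(\theta-\gamma s)<0$ at $|S|^2=0$, and $-sf(2s)<0$ at $|S|^2=3s^2$. This contradiction shows that $s\le\frac12$, which is the asserted semi-definiteness.

In the splitting $\RR n\oplus n^\perp$, the matrix $\sqrt{2/3}\,Q+\frac13Id$ has first diagonal entry $(1+2t)/3$. Its off-diagonal column has length $|V_1|/\sqrt3$, and its tangential block has largest eigenvalue $(1-t+\sqrt3|V_2|)/3$. The Cauchy--Schwarz inequality for this matrix gives \eqref{hull}.
\end{proof}

\end{document}
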